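\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\dm}{d^{\times}\!}
\newcommand{\odd}{\omega^{\mathrm{odd}}}
\newcommand{\even}{\omega^{\mathrm{even}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Lyapunov spectrum of the log-gamma polymer]{The Lyapunov spectrum of the log-gamma polymer on a strip and Wilson ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all Lyapunov exponents of the log-gamma polymer on a strip of any width with positive boundary parameters. Equivalently, we find the quenched free energy of any number $k$ of non-intersecting polymers. The answer is the mean of a linear statistic of $k$ random points whose law is a multivariate degeneration of the Askey--Wilson law. We deduce that on a wide strip the leading exponents are equally spaced, with spacing inversely proportional to the width. In the weak disorder limit we obtain a closed formula which agrees with Kardar's replica prediction.
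\end{abstract}
\maketitle

\section{Introduction}
\subsection{Log-gamma polymer on a strip}
The log-gamma polymer was introduced by Sepp\"al\"ainen \cite{Sep}. We consider its version with two boundaries, due to Barraquand, Corwin and Yang \cite{BCY}. Fix $N\ge2$ and $\alpha,u,v>0$. The vertices $(n,t)$ of the strip $0\le n-t\le N$ carry independent gamma variables $g(n,t)$ of scale one. Their shape is $\alpha+u$ when $n=t$, $\alpha+v$ when $n=t+N$, and $2\alpha$ otherwise. Partition functions vanish outside the strip, and inside it they satisfy
\[
Z(n,t)=\big(Z(n-1,t)+Z(n,t-1)\big)/g(n,t).
\]

For $g\in(0,\infty)^m$, let $A(g)$ be the lower bidiagonal matrix with diagonal $g$ and subdiagonal entries $-1$. Let $S(f_1,\dots,f_m)=(f_2,\dots,f_m,0)$. With $m=N+1$, the partition functions in row $t$ are obtained from those in row $t-1$ by applying the matrix
\[
M_t=A\big(g(t,t),\dots,g(t+N,t)\big)^{-1}S .
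\]
These matrices are independent and identically distributed. Their Lyapunov exponents $\gamma_1\ge\gamma_2\ge\cdots$ are defined by the almost sure limits
\[
\Lambda_k=\gamma_1+\dots+\gamma_k=\lim_{t\to\infty}\tfrac1t\log\big\|\textstyle\bigwedge^k(M_t\cdots M_1)\big\| .
\]
By the Lindstr\"om--Gessel--Viennot lemma, $\Lambda_k$ is the free energy per row of $k$ vertex-disjoint polymers. The gap $\gamma_1-\gamma_2$ is the exponential rate at which height profiles driven by the same noise merge. For the Burgers and KPZ equations such merging was studied in \cite{Sinai,Parekh}, without an explicit rate.

The top exponent is understood. Its stationary measure is the two-layer measure of \cite{BCY}, for which Barraquand \cite{Bar} derived integral formulas. For the lower exponents we know only of predictions. Kardar \cite{Kardar}, see also \cite{EK}, computed the free energy of non-crossing lines in the continuum by the replica Bethe ansatz. Barraquand and Le Doussal \cite{BLD} treated stationary non-intersecting polymers on the whole line. Exactly known Lyapunov spectra are rare in general; the classical examples are matrices of size two \cite{Dyson} and rotationally invariant matrices \cite{Newman}. To our knowledge, the problem of computing $\Lambda_k$ on a strip has remained open for $k\ge2$.

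\subsection{Overview of the main results}
Our integral representation parallels that of Bryc and Weso\l owski \cite{BW} for the open exclusion process, which builds on \cite{USW}. They write the boundary vector of a matrix product as the mean of a vector of eigenfunctions, evaluated at a random point with an Askey--Wilson law. Every transfer matrix then turns into a scalar factor under the expectation, and asymptotics can be read from the law of the point. We prove a representation of this kind in rank $k$. The point becomes a vector $Y\in\RR^k$, and Whittaker functions replace the orthogonal polynomials. Where \cite{BW} uses a Markov process, a single marginal will suffice for us.

Sections \ref{S:MS} and \ref{S:W} introduce the matrix product and the law of $Y$. Theorem \ref{T:rep} in Section \ref{S:rep} connects them. In Section \ref{S:Ly} we show that the matrix product describes a stationary measure for the action of $M_t$ on $k$-planes. This gives our main result, Theorem \ref{T:Ly}:
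\[
\gamma_1+\dots+\gamma_k=-2\,\EE\sum_{j=1}^k\operatorname{Re}\psi(\alpha+iY_j),\qquad \psi=\Gamma'/\Gamma .
\]
Section \ref{S:ex} treats the last finite exponents and checks the formula against a direct count. Section \ref{S:lim} contains two limit theorems. We do not treat $u\le0$ or $v\le 0$.

\subsection{Matrix solution}\label{S:MS}
We write $\dm z=\prod dz_j/z_j$, and $|z|$ for the product of the entries of a positive vector $z$. Let $\HH_{m,r}$ be the set of $m\times m$ matrices
\begin{equation}\label{H}
H=A(g_{\cdot r})^{-1}\cdots A(g_{\cdot1})^{-1},\qquad g_{ij}>0 .
\end{equation}
For $l\le\min(i,r)$, let $\tau_l(i)>0$ be the minor of $H$ with rows $i-l+1,\dots,i$ and columns $1,\dots,l$. Put $\tau_0(i)=1$. The \emph{pattern} of $H$ is the array $z_{i,l}=\tau_l(i)/\tau_{l-1}(i)$, with rows $z_1,\dots,z_m$. The last row $z_m$ is the \emph{shape} of $H$.

For $r\le m$, the pattern is a coordinate system on $\HH_{m,r}$ that ranges over all positive arrays, and $H_{ii}=|z_i|/|z_{i-1}|$ with $|z_0|=1$; see \cite{NY}. In particular $|z_m|=\det H$. For $r\le m$ and $x\in\RR^m$ define
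\begin{gather*}
\en(z)=\sum\frac{z_{i-1,l}}{z_{i,l}}+\sum\frac{z_{i,l+1}}{z_{i-1,l}},\\
P^r_x(dH)=\prod_{i=1}^m\Big(\frac{|z_i|}{|z_{i-1}|}\Big)^{-x_i}e^{-\en(z)-1/z_{r,r}}\,\dm z ,
\end{gather*}
where the sums run over all ratios whose two entries exist. Let $F_x(\la)$ be the density of the shape under $P_x^r$ with respect to $\dm\la$. When $m=r$ we have $F_\theta(\la)=\Psi_\theta(\la)e^{-1/\la_r}$, and this defines the Whittaker function $\Psi_\theta$. It is symmetric in $\theta$. We use the same formulas for complex parameters.

The following is the basic property of the geometric RSK correspondence, \cite{COSZ} and \cite[Section 3]{OSZ}.

\smallskip\noindent
\textbf{Geometric RSK.} \emph{Let $r\le m$. Let $z'$ be the triangular pattern whose $j$-th row is the shape of $A(g_{\cdot j})^{-1}\cdots A(g_{\cdot1})^{-1}$, so that $z'_r=z_m$. Then $g\mapsto(z,z')$ is a bijection which preserves $\dm$, and
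\[
\sum_{i,j} g_{ij}=1/z_{r,r}+\en(z)+\en(z'),\quad \prod_jg_{ij}=\frac{|z_{i-1}|}{|z_i|},\quad \prod_ig_{ij}=\frac{|z'_{j-1}|}{|z'_j|}.
\]}

So the measure $\prod g_{ij}^{x_i+\theta_j}e^{-g_{ij}}\dm g$ induces the measure $\Psi_\theta(z_m)P^r_x(dH)$. Taking total masses gives
\begin{equation}\label{Cauchy}
\int F_x(\la)\Psi_\theta(\la)\,\dm\la=\prod_{i,l}\Gamma(x_i+\theta_l),\qquad \operatorname{Re}(x_i+\theta_l)>0 .
\end{equation}

We need two more consequences. For $\ka,\la\in(0,\infty)^r$ and $\nu\in(0,\infty)^{r+1}$ put
\begin{align*}
T_b(\ka,\la)&=\Big(\frac{|\la|}{|\ka|}\Big)^{-b}\exp\Big(-\sum_{l=1}^r\frac{\ka_l}{\la_l}-\sum_{l=1}^{r-1}\frac{\la_{l+1}}{\ka_l}\Big),\\
R_a(\la,\nu)&=\Big(\frac{|\nu|}{|\la|}\Big)^{-a}\exp\Big(-\sum_{l=1}^r\frac{\la_l}{\nu_l}-\sum_{l=1}^{r}\frac{\nu_{l+1}}{\la_l}\Big).
\end{align*}

\begin{lemma}\label{L:branch}
Let $r<m$ and $x_1,\dots,x_m,a>0$. Let $H$ be distributed according to $P_x^r$, and let $\la$ be its shape.
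\begin{enumerate}
\item[(i)] Delete the last row and column of $H$. The resulting matrix $H'$, of shape $\ka$, and $\la$ have joint measure $P^r_{x_1,\dots,x_{m-1}}(dH')T_{x_m}(\ka,\la)\dm\la$. Deleting the first row and column instead gives $P^r_{x_2,\dots,x_m}(dH'')T_{x_1}(\ka,\la)\dm\la$, where $\ka$ is now the shape of the resulting matrix $H''$.
\item[(ii)] Give $A=A(g)$ the independent measure $\prod g_i^{x_i+a}e^{-g_i}\dm g$. Let $\hat H$, of shape $\nu$, be either $A^{-1}H$ or $HA^{-1}$. In both cases $(\hat H,\la)$ has measure $P_x^{r+1}(d\hat H)R_a(\la,\nu)\dm\la$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim in (i) is the definition of $P_x^r$. For $\hat H=A^{-1}H$, apply geometric RSK with $r$ factors and $\theta=0$, and with $r+1$ factors and $\theta=(0,\dots,0,a)$. This gives (ii) with both measures multiplied by $\Psi_0(\la)>0$, and we divide by this factor.

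Reflection in the antidiagonal preserves shapes, and it rotates the array $(g_{ij})$ in \eqref{H} by a half-turn. Taking $\theta=0$ and dividing by $\Psi_0$ again, we see that it sends $P^r_x$ to $P^r_{x_m,\dots,x_1}$. The two remaining claims are the reflections of the two just proved.
\end{proof}

From now on $r=2k$. Let
\[
\chi(\la)=\frac{\la_1\la_3\cdots}{\la_2\la_4\cdots},\qquad K(x;a)=\int F_x(\la)\chi(\la)^{-a}\,\dm\la .
\]
Our matrix solution is the probability measure
\[
\mu_{x;a}(dH)=K(x;a)^{-1}\chi(z_m)^{-a}P_x^{2k}(dH).
\]
Its normalizing constant is the product of transfer operators
\[
K(x;a)=\langle F_{x_1,\dots,x_r}|T_{x_{r+1}}\cdots T_{x_m}|\chi^{-a}\rangle,
\]
which Theorem \ref{T:rep} shows to be finite. For $k=1$, $\mu_{x;a}$ is the two-layer measure of \cite{BCY}.

\subsection{Wilson ensembles}\label{S:W}
For $y\in\RR^k$ put
\begin{gather*}
\Pi_x(y)=\prod_{j=1}^k\Gamma(x+iy_j)\Gamma(x-iy_j),\\
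\WW(y)=\frac1{(4\pi)^kk!}\prod_j|\Gamma(2iy_j)|^{-2}\prod_{j<l}|\Gamma(iy_j-iy_l)\Gamma(iy_j+iy_l)|^{-2}.
\end{gather*}
Let $\beta$ run over the $k^2$ vectors $2e_j$ and $e_j\pm e_l$, $j<l$. Then
\begin{equation}\label{Wsinh}
\WW(y)=\mathrm{const}\cdot\prod_\beta(\beta\cdot y)\sinh(\pi\beta\cdot y),\qquad \sum_\beta|\beta\cdot y|\le2k\|y\|_1 .
\end{equation}
By Stirling's formula, $\Pi_x(y)e^{\pi\|y\|_1}$ grows at most polynomially. So for $n>2k$ positive parameters the function $\Pi_{x_1}\cdots\Pi_{x_n}\WW$ is integrable. We call its normalization the \emph{Wilson ensemble} with parameters $x_1,\dots,x_n$. For $k=1$ and $n=4$ this is Wilson's law, the $q\to1$ limit of the Askey--Wilson law. For $k=1$ and $n=3$ it is the continuous dual Hahn law which appears in \cite{CK}.

We use three known results. In the first two, all parameters have positive real parts. The first is Gustafson's integral \cite{Gus}:
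\begin{equation}\label{Gus}
\int_{\RR^k}\prod_{i=1}^{2k+2}\Pi_{x_i}(y)\,\WW(y)\,dy=\frac{\prod_{i<j}\Gamma(x_i+x_j)}{\Gamma(x_1+\dots+x_{2k+2})}.
\end{equation}
The second is the Bump--Friedberg identity, \cite{Stade} and \cite[Section 5]{OSZ}, valid for any number $n$ of variables:
\begin{equation}\label{BF}
\int\Psi_{x}(\la)\chi(\la)^{-a}e^{-1/\la_n}\,\dm\la=\prod_i\Gamma(x_i+a)\prod_{i<j}\Gamma(x_i+x_j).
\end{equation}
The third is the Plancherel theorem, see \cite[Section 2]{OSZ}. The transform $h\mapsto\int h\,\Psi_{i\theta}\,\dm\la$, $\theta\in\RR^r$, extends to an isometry of $L^2(\dm\la)$ into a weighted $L^2$ space on $\RR^r$. Since $|\Psi_{i\theta}|\le\Psi_0$, truncation shows that the extension is given by the same integral whenever $h\Psi_0$ is integrable.

\section{Representing the matrix solution by the auxiliary random vector}\label{S:rep}

\begin{theorem}\label{T:rep}
If $m\ge2k+1$ and $x_1,\dots,x_m,a>0$, then
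\begin{equation}\label{rep}
K(x;a)=\int_{\RR^k}\Pi_a(y)\prod_{i=1}^m\Pi_{x_i}(y)\,\WW(y)\,dy .
\end{equation}
Consequently, if $Y$ has the Wilson ensemble law with parameters $x_1,\dots,x_m,a$, and $t_i>-x_i$, then
\[
\int\prod_{i=1}^mH_{ii}^{-t_i}\,\mu_{x;a}(dH)=\EE\prod_{i=1}^m\frac{\Pi_{x_i+t_i}(Y)}{\Pi_{x_i}(Y)} .
\]
\end{theorem}

The second formula follows from the first, because its left side is $K(x+t;a)/K(x;a)$. We prove \eqref{rep} in Section \ref{S:prep}.

\begin{remark}
For $k=1$, formula \eqref{rep} is in \cite{Bar}. Its analogue for Schur functions is the integral over the symplectic group in \cite{BR}; compare also the bounded Littlewood identities of \cite{RW}.
\end{remark}

\subsection{Proof of Theorem \ref{T:rep}}\label{S:prep}
Put $b=x_m$, $x'=(x_1,\dots,x_{m-1})$, and introduce the boundary vector
\[
B(\ka)=\int T_b(\ka,\la)\chi(\la)^{-a}\,\dm\la,\qquad\text{so that}\qquad K(x;a)=\int F_{x'}B\,\dm\ka .
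\]
We will show that $B$ coincides with the average of Whittaker functions
\begin{equation}\label{Phi}
\Phi(\ka)=\int_{\RR^k}\Psi_{(iy,-iy)}(\ka)\,\Pi_a(y)\Pi_b(y)\WW(y)\,dy .
\end{equation}

\subsubsection*{Step 1: Convergence}
A superscript $c\in(0,1]$ will mean that all exponential factors in the definition of $\Psi$ or $F$ are raised to the power $c$. Geometric RSK, applied with $e^{-cg}$ in place of $e^{-g}$, gives
\begin{equation}\label{finite}
\int F^c_{x'}\Psi_0^c\,\dm\ka<\infty\qquad\text{for positive }x'.
\end{equation}

Let $\theta\in\RR^r$. By symmetry of $\Psi$ we may assume $\theta_1\le\dots\le\theta_r$. Fix $0<\phi<\pi/2$ and $c=\cos\phi$. In the integral for $\Psi_{i\theta}$, shift every variable $\log z_{j,l}$ by $i\phi(r-j)$. This leaves the top row unchanged and multiplies each term of $\en$ by $e^{\pm i\phi}$. The real part of $\en$ stays at least $c\,\en$ during the shift, which justifies it. The monomial is multiplied by $\exp(\phi\sum_j\theta_j(r+1-2j))$. Hence
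\[
|\Psi_{i\theta}(\ka)|\le\exp\Big(-\phi\sum_{j<l}|\theta_j-\theta_l|\Big)\Psi_0^c(\ka).
\]
For $\theta=(y,-y)$ the sum equals $2\sum_\beta|\beta\cdot y|-2\|y\|_1$. By \eqref{Wsinh}, the integrand in \eqref{Phi} is therefore bounded by $\Psi_0^c(\ka)$ times a polynomial in $\|y\|_1$ times
\[
\exp\big((2k(\pi-2\phi)+2\phi-2\pi)\|y\|_1\big).
\]
This is integrable when $\phi$ is close to $\pi/2$. Thus $|\Phi|\le C\Psi_0^c$. By \eqref{finite} we may use Fubini's theorem, and \eqref{Cauchy} gives
\begin{equation}\label{FPhi}
\int F_{x'}\Phi\,\dm\ka=\int\Pi_a\Pi_b\prod_{i=1}^{m-1}\Pi_{x_i}\,\WW\,dy .
\end{equation}
This holds for all complex $x'$ with positive real parts.

\subsubsection*{Step 2: The case $m=2k+1$}
Here $F_x(\la)=\Psi_x(\la_1,\dots,\la_{2k},1)$, where the Whittaker function has $2k+1$ variables. This function is homogeneous of degree $-\sum x_i$. Integrating over the scale $\la_{2k+1}$ in \eqref{BF} gives
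\[
\Gamma\Big(a+\sum x_i\Big)K(x;a)=\prod_i\Gamma(x_i+a)\prod_{i<j}\Gamma(x_i+x_j).
\]
By \eqref{Gus}, this proves \eqref{rep} for $m=2k+1$, including for complex $x'$.

\subsubsection*{Step 3: Identifying the boundary vector}
For $s>0$ let
\[
h(\ka)=(\Phi(\ka)-B(\ka))\,|\ka|^{-s}e^{-1/\ka_r}.
\]
Apply Step 2 and \eqref{FPhi} with the $r$ parameters $x'_l=s+i\theta_l$. We get $\int h\Psi_{i\theta}\,\dm\ka=0$ for all $\theta\in\RR^r$, and $h\Psi_0$ is integrable.

We claim that $h\in L^2(\dm\ka)$ for large $s$. The square of the part coming from $\Phi$ is at most $CF^c_{(2s,\dots,2s)}\Psi_0^c$, which is integrable by \eqref{finite}. For the other part, use the coordinates $p_l=\ka_l/\ka_{l-1}$, $2\le l\le r$, and $p_{r+1}=1/\ka_r$. The integral defining $B$ factors over the $\la_l$ into a gamma integral and $r-1$ Bessel integrals, and $B$ is homogeneous of degree zero. Hence
\[
B\le C\prod_{l=2}^r(p_l^{C}+p_l^{-C})e^{-\sqrt{p_l}},\qquad\text{while}\qquad
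|\ka|^{-s}e^{-1/\ka_r}=e^{-p_{r+1}}\prod_{l=2}^{r+1}p_l^{(l-1)s}.
\]
The claim follows. By the Plancherel theorem $h=0$, so $B=\Phi$ almost everywhere. Now \eqref{FPhi} is \eqref{rep} for every $m\ge2k+1$. \qed

\section{Application to Lyapunov exponents}\label{S:Ly}

\begin{theorem}\label{T:Ly}
Let $\alpha,u,v>0$ and $1\le k\le N/2$. Let $Y\in\RR^k$ have density proportional to $\Pi_u\Pi_v\Pi_\alpha^N\,\WW$. Then
\begin{equation}\label{main}
\Lambda_k=-2\,\EE\sum_{j=1}^k\operatorname{Re}\psi(\alpha+iY_j)
=-\frac1N\frac{\partial}{\partial\alpha}\log\int_{\RR^k}\Pi_u\Pi_v\Pi_\alpha^N\,\WW\,dy .
\end{equation}
\end{theorem}

For even $N$ this gives all the finite exponents. For odd $N$ there is one more, which is elementary; see Section \ref{S:ex}. We first construct a stationary measure, and then prove the theorem in Section \ref{S:pLy}.

\subsection{A stationary measure on $k$-planes}
In this subsection, let $H\in\HH_{m,r}$ have shape $\la$, and let $l\le\min(m,r)$. Since $\tau_l(m)>0$, the span of the first $l$ columns of $H$ contains a unique vector $\zeta_l$ whose last $l$ entries are $(1,0,\dots,0)$. Vectors of this kind appear in the twist map of \cite{BFZ}. We write $\zeta',\zeta'',\hat\zeta$ for the corresponding vectors of $H',H'',\hat H$, and we keep the notation of Lemma \ref{L:branch}.

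\begin{lemma}\label{L:zeta}
Let $l\le\min(m,r)$. In (b)--(d) assume that $r<m$.
\begin{enumerate}
\item[(a)] Append a zero entry to each $\zeta'_l$, and put $\zeta'_0=e_m$. Then $\zeta_l=\zeta'_{l-1}+(\ka_l/\la_l)\zeta'_l$, where the last term is absent if $l=m$.
\item[(b)] Let a bar denote deletion of the first entry. Then $\bar\zeta_l=\zeta''_l+(\la_{l+1}/\ka_l)\bar\zeta_{l+1}$ for $l<r$, and $\bar\zeta_r=\zeta''_r$.
\item[(c)] If $\hat H=A^{-1}H$, then $A^{-1}\zeta_l=(\nu_l/\la_l)(\hat\zeta_l+A^{-1}\zeta_{l-1})$, with $\zeta_0=0$.
\item[(d)] If $\hat H=HA^{-1}$, then $\zeta_l=\hat\zeta_l+(\nu_{l+1}/\la_l)\hat\zeta_{l+1}$.
\end{enumerate}
\end{lemma}

The proof is linear algebra, and it is given in Appendix \ref{S:app}. Let $m=N+1$, so that $r=2k<m$. Define the $k$-vectors
\[
\odd(H)=\zeta_{2k-1}\wedge\dots\wedge\zeta_3\wedge\zeta_1,\qquad \even(H)=\zeta_{2k}\wedge\dots\wedge\zeta_4\wedge\zeta_2,
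\]
\[
\Omega(H;c_j)=(\zeta_{2k-1}+c_k\zeta_{2k})\wedge\dots\wedge(\zeta_1+c_1\zeta_2).
\]
Matrices act on $k$-vectors through their exterior powers. Lemma \ref{L:zeta} expresses four different $k$-vectors in one common form:
\begin{align}
\even(H)&=\Omega(H';\ka_{2j}/\la_{2j}),\label{a}\\
\overline{\odd(H)}&=\Omega(H'';\la_{2j}/\ka_{2j-1}),\label{b}\\
A^{-1}\even(H)&=G\cdot\Omega(A^{-1}H;\la_{2j-1}/\nu_{2j-1}),\qquad G=\prod_{l=1}^{2k}\frac{\nu_l}{\la_l},\label{c}\\
\odd(H)&=\Omega(HA^{-1};\nu_{2j}/\la_{2j-1}).\label{d}
\end{align}
In \eqref{a} the vectors on the right have a zero appended. To obtain \eqref{b} and \eqref{c}, apply the lemma twice. The leftover term is a multiple of $\bar\zeta_{2j+1}$, respectively of $A^{-1}\zeta_{2j-2}$, and it drops out of the wedge product.

We also need a path description of the $\zeta_l$. Iterate part (a). Then $\zeta_l(i)$ is the total weight of the paths from $(m,l)$ to the terminal vertex $(i-1,0)$, with the following steps for $n\ge l'\ge1$:
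\begin{equation}\label{paths}
\begin{aligned}
(n,l')&\to(n-1,l'-1)&&\text{with weight }1,\\
(n,l')&\to(n-1,l')&&\text{with weight }z_{n-1,l'}/z_{n,l'},\text{ if }l'<n .
\end{aligned}
\end{equation}

Call a set $I=\{i_1>\dots>i_k\}$ \emph{admissible} if $i_j\le m-2j+2$ for all $j$. Let $I_0=\{m,m-2,\dots,m-2k+2\}$. The $I_0$-coordinates of $\odd$ and of $\Omega$ are equal to $1$.

By the Lindstr\"om--Gessel--Viennot lemma, all coordinates of $\odd$ are non-negative. The admissible coordinates are positive. Indeed, let the $j$-th path stay at level $2j-1$ as long as it can, and then descend directly to $(i_j-1,0)$. These paths are disjoint.

\begin{proposition}\label{P:stat}
Let $H\sim\mu_{(u,\alpha,\dots,\alpha);v}$ be independent of $M=M_1$, and let $\omega=\odd(H)$. Then $M\omega=G\omega'$, where $G>0$ and $\omega'$ has the same law as $\omega$. Moreover, $\log G$ is integrable, and
\begin{equation}\label{EG}
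\EE\log G=-\frac{\partial}{\partial a}\log K\big((u,\alpha,\dots,\alpha,v);a\big)\Big|_{a=\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
Write $x=(u,\alpha,\dots,\alpha,v)\in\RR^m$. We use three involutions of the geometric Bender--Knuth type. Each of them preserves $\dm$.

\smallskip\noindent\emph{Step 1: The left boundary.}
By \eqref{paths}, $\bar\omega$ does not depend on $z_{1,1}$. The involution $z_{1,1}\mapsto z_{2,1}z_{2,2}/z_{1,1}$ preserves $\en$ and exchanges the first two parameters of the measure. So in computing the law of $\bar\omega$ we may take $H\sim\mu_{(\alpha,u,\alpha,\dots,\alpha);v}$.

\smallskip\noindent\emph{Step 2: The shift.}
The involution
\begin{equation}\label{toggle}
\la_{2j}\mapsto\ka_{2j-1}\ka_{2j}/\la_{2j},\qquad j=1,\dots,k,
\end{equation}
exchanges $\la_{2j}/\ka_{2j-1}$ with $\ka_{2j}/\la_{2j}$. The monomial part of $T_b(\ka,\la)\chi(\la)^{-a}$ is
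\[
|\ka|^b\prod_j\la_{2j-1}^{-a-b}\la_{2j}^{a-b}.
\]
Therefore \eqref{toggle} turns $T_b\chi^{-a}$ into $T_a\chi^{-b}$.

Let $\tilde H\sim\mu_{x;\alpha}$. Delete the first row and column of $H$, and the last row and column of $\tilde H$. By Lemma \ref{L:branch}(i), both resulting pairs have measures built on $P^r_{u,\alpha,\dots,\alpha}$, with kernels $T_\alpha\chi^{-v}$ and $T_v\chi^{-\alpha}$ respectively. So \eqref{toggle} maps one pair to the other. Comparing \eqref{b} with \eqref{a}, we conclude that $S\omega$ has the law of $\even(\tilde H)$.

\smallskip\noindent\emph{Step 3: The new row of weights.}
We have $M=A^{-1}S$, and the diagonal entries of $A$ are independent gamma variables with shapes $x_i+\alpha$. Let $\la$ now denote the shape of $\tilde H$. By Lemma \ref{L:branch}(ii), for both $\hat H=A^{-1}\tilde H$ and $\hat H=\tilde HA^{-1}$ the law of $(\hat H,\la)$ is proportional to
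\begin{equation}\label{joint}
P_x^{r+1}(d\hat H)\,R_\alpha(\la,\nu)\chi(\la)^{-\alpha}\,\dm\la .
\end{equation}
The powers of $\la_{2j-1}$ cancel in \eqref{joint}. Hence this law is invariant under
\begin{equation}\label{toggle2}
\la_{2j-1}\mapsto\nu_{2j-1}\nu_{2j}/\la_{2j-1},\qquad j=1,\dots,k,
\end{equation}
which exchanges $\la_{2j-1}/\nu_{2j-1}$ with $\nu_{2j}/\la_{2j-1}$. Comparing \eqref{c} with \eqref{d}, we get $A^{-1}\even(\tilde H)=G\omega'$, where $\omega'$ has the law of $\odd(\tilde H)$. Note that $G$ is the $I_0$-coordinate of this $k$-vector, so $G$ and $\omega'$ are functions of it.

\smallskip\noindent\emph{Step 4: The right boundary.}
By Lemma \ref{L:zeta}(a), $\odd(\tilde H)$ depends only on $\tilde H'$ and on $\la_1,\la_3,\dots,\la_{2k-1}$. The involution \eqref{toggle} fixes these variables, and it carries $\mu_{x;\alpha}$ to $\mu_{(u,\alpha,\dots,\alpha);v}$. Thus $\omega'$ has the law of $\omega$.

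\smallskip\noindent\emph{Step 5: The mean of $\log G$.}
Let $\hat z$ be the pattern of $\hat H=A^{-1}\tilde H$. The density \eqref{joint} is a monomial times $e^{-U}$, where
\[
U=\en(\hat z)+\frac1{\hat z_{r+1,r+1}}+\sum_{l=1}^r\Big(\frac{\la_l}{\nu_l}+\frac{\nu_{l+1}}{\la_l}\Big).
\]
Multiplying $\hat z_{i,l}$ by $s^{i-2l+r+2}$ and $\la_l$ by $s^{m-2l+r+1}$ divides $U$ by $s$. So the integral remains finite when $e^{-U}$ is replaced by $e^{-U/2}$, and $U$ has an exponential moment.

Every ratio $\la_l/\nu_l$ is at most $U$, so $G\ge U^{-r}$. On the other hand $G=1/(\nu_{r+1}\det A)$, and $1/\nu_{r+1}=1/\hat z_{m,r+1}$ is a product of $m-r$ terms of $U$. Hence $G\le U^{m-r}/\det A$, and $\log G$ is integrable.

By Theorem \ref{T:rep}, $K(x;a)$ is finite for $a$ near $\alpha$. So $\log\chi(\la)$ is integrable, and its mean is the right side of \eqref{EG}. Finally,
\[
G/\chi(\la)=\prod_{j=1}^k\nu_{2j-1}\nu_{2j}/\la_{2j-1}^2
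\]
is inverted by \eqref{toggle2}. Its logarithm therefore has mean zero, which proves \eqref{EG}.
\end{proof}

\subsection{Proof of Theorem \ref{T:Ly}}\label{S:pLy}
Let $\omega_0$ have the law of $\omega$ in Proposition \ref{P:stat}, independently of all $M_t$. Define $M_t\omega_{t-1}=G_t\omega_t$, where $\omega_t$ has $I_0$-coordinate $1$. Then $(G_t,\omega_t)$ is a stationary sequence, and
\[
M_t\cdots M_1\omega_0=G_1\cdots G_t\,\omega_t .
\]
We must show that this vector grows at the rate $\Lambda_k$.

Suppose that the projection of a subspace $V$ onto the last $2s$ coordinates has dimension at most $s$. Then so does the projection of $SV$ onto the last $2s+1$ coordinates. The last $2s+2$ entries of $A^{-1}f$ are determined linearly by the first of them and by the last $2s+1$ entries of $f$. So $MV$ has the same property as $V$, with $s+1$ in place of $s$.

By induction, the range of $M_k\cdots M_1$ has this property for all $s\le k$. A non-admissible set has $j$ elements among the last $2j-2$ indices for some $j$. Hence the columns of $\bigwedge^k(M_k\cdots M_1)$ are supported on admissible sets. They are then bounded entrywise by a finite random multiple of $\omega_k$, since the admissible coordinates of $\omega_k$ are positive.

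All minors of the matrices $M_t$ are non-negative. So there is a finite random $C$ such that, for all $t\ge k$,
\[
\big\|\textstyle\bigwedge^k(M_t\cdots M_1)\big\|\le C\|M_t\cdots M_1\omega_0\| .
\]
The reverse inequality holds with the constant $\|\omega_0\|$. Thus $t^{-1}\log\|M_t\cdots M_1\omega_0\|\to\Lambda_k$ almost surely.

By stationarity, $t^{-1}\log\|\omega_t\|\to0$ in probability. By the ergodic theorem, $t^{-1}\sum_{s\le t}\log G_s$ converges in $L^1$. Its limit must be the constant $\Lambda_k$, so $\Lambda_k=\EE\log G$. Now insert \eqref{rep} into \eqref{EG} and differentiate under the integral, using
\[
\partial_a\log\Pi_a(y)=2\sum_j\operatorname{Re}\psi(a+iy_j).
\]
This gives \eqref{main}. \qed

\section{Some explicit formulas}\label{S:ex}
The antidiagonals $n+t=\mathrm{const}$ meet the strip alternately in $\lceil N/2\rceil$ and $\lfloor N/2\rfloor+1$ vertices. A long path visits each antidiagonal in its range once. Therefore $\gamma_k=-\infty$ for $k>\lceil N/2\rceil$. Let
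\[
\Lambda_*=-(N-1)\psi(2\alpha)-\psi(\alpha+u)-\psi(\alpha+v)
\]
be the expected sum of the logarithms of the weights in one row. If $N$ is odd, then $(N+1)/2$ disjoint paths cover all vertices away from their ends, so $\Lambda_{(N+1)/2}=\Lambda_*$. Together with Theorem \ref{T:Ly}, this determines the whole spectrum.

When $N=2k$, the integral in \eqref{main} is Gustafson's integral \eqref{Gus}, and we get
\[
\Lambda_{N/2}=\Lambda_*+\psi(N\alpha+u+v).
\]
This case gives an independent check. The $k$ paths fill each short antidiagonal and miss one arbitrary vertex of each long one. So every long antidiagonal contributes the product of its weights times the sum of its variables $g$. That sum has a gamma law of shape $N\alpha+u+v$, in agreement with the formula.

\section{Limits of wide strips}\label{S:lim}

\begin{theorem}\label{T:wide}
Fix $\alpha,u,v>0$ and $k\ge1$. As $N\to\infty$,
\[
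\gamma_k=-2\psi(\alpha)-\frac{(4k-1)|\psi''(\alpha)|}{2\psi'(\alpha)N}+o(1/N).
\]
In particular, $N(\gamma_k-\gamma_{k+1})\to2|\psi''(\alpha)|/\psi'(\alpha)$.
\end{theorem}

In the next limit all weights are identically distributed, and the disorder becomes weak.

\begin{theorem}\label{T:weak}
Fix $k\ge1$ and let $u=v=\alpha$. If $\alpha\to\infty$ and $N/\alpha\to L\in(0,\infty)$, then
\[
\frac{\alpha^2}2\big(\gamma_k+2\psi(\alpha)\big)\longrightarrow-\frac{4k-1}{4L}-\frac{\pi^2k^2}{2L^2}.
\]
\end{theorem}

\begin{remark}
The last term is the $k$-th Dirichlet eigenvalue of $\frac12\partial_x^2$ on $[0,L]$, and the term before it is caused by the disorder. Sum the limit over the first $k$ exponents, divide by $L$, and let $L\to\infty$ with $k/L\to\rho$. The result is $-\rho^2/2-\pi^2\rho^3/6$. This is the nonlinear part of the replica formula for non-crossing lines of density $\rho$ in \cite{Kardar,EK}. Theorem \ref{T:weak} concerns limits of the lattice exponents. We do not prove that these limits are the exponents of the stochastic heat equation.
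\end{remark}

\begin{proof}[Proof of Theorems \ref{T:wide} and \ref{T:weak}]
For real $y$, the product formula for $\Gamma$ gives
\begin{align*}
V(y)&:=-2\log\frac{|\Gamma(\alpha+iy)|}{\Gamma(\alpha)}=\sum_{n\ge0}\log\Big(1+\frac{y^2}{(\alpha+n)^2}\Big),\\
D(y)&:=2\operatorname{Re}\psi(\alpha+iy)-2\psi(\alpha)=\sum_{n\ge0}\frac{2y^2}{(\alpha+n)((\alpha+n)^2+y^2)} .
\end{align*}
Both $V(y)/(\psi'(\alpha)y^2)$ and $D(y)/(|\psi''(\alpha)|y^2)$ lie between $(1+y^2/\alpha^2)^{-1}$ and $1$. Comparison with an integral gives $V(y)\ge c\min(y^2/\alpha,|y|)$ for an absolute constant $c>0$.

Let $Q(y)=\prod_\beta\beta\cdot y$, a homogeneous polynomial of degree $k^2$. By \eqref{Wsinh}, $\WW(y)\le CQ(y)^2e^{2\pi k\|y\|_1}$, and $\WW/Q^2$ has a positive limit at $0$. Also $\Pi_u\le\Pi_u(0)$ and $\Pi_v\le\Pi_v(0)$. These bounds justify dominated convergence in both limits below. By Theorem \ref{T:Ly},
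\[
\Lambda_k+2k\psi(\alpha)=-\EE\sum_jD(Y_j).
\]

In Theorem \ref{T:wide}, the vector $\sqrt N\,Y$ converges, with its second moments, to the law proportional to $Q(y)^2e^{-\psi'(\alpha)\|y\|_2^2}\,dy$. By homogeneity, the mean of $\|y\|_2^2$ under this law is $(2k^2+k)/(2\psi'(\alpha))$. Hence
\[
N\big(\Lambda_k+2k\psi(\alpha)\big)\to-\frac{(2k^2+k)|\psi''(\alpha)|}{2\psi'(\alpha)} .
\]
Subtracting the same formula for $k-1$ proves the theorem.

In Theorem \ref{T:weak} we have $(N+2)V(y)\to Ly^2$ and $\alpha^2D(y)\to y^2$. Therefore
\[
\alpha^2\big(\Lambda_k+2k\psi(\alpha)\big)\to\frac{d}{dL}\log J(L),\qquad J(L)=\int e^{-L\|y\|_2^2}\,\WW(y)\,dy .
\]
Let $\delta=(k,k-1,\dots,1)$. By Weyl's denominator formula,
\[
\prod_\beta2\sinh(\pi\beta\cdot y)=\sum_w\det(w)\,e^{2\pi w\delta\cdot y},
\]
where $w$ runs over signed permutations. The polynomial $Q$ is harmonic, and $Q(wy)=\det(w)Q(y)$. So all terms contribute equally to $J$, and completing the square gives
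\[
J(L)=C\,L^{-k/2}\,Q(\pi\delta/L)\,e^{\pi^2\|\delta\|_2^2/L}=C'L^{-k^2-k/2}\exp\Big(\frac{\pi^2}L\sum_{j=1}^kj^2\Big).
\]
Take the logarithmic derivative, subtract the same expression for $k-1$, and divide by two.
\end{proof}

\appendix
\section{Proof of Lemma \ref{L:zeta}}\label{S:app}
Two facts apply to each of the matrices in the lemma. We state them for $H$.
\begin{itemize}
\item Since $\tau_l(m)\ne0$, a combination of the first $l$ columns whose last $l$ entries vanish is zero.
\item By Cramer's rule, the coefficient of the $l$-th column in $\zeta_l$ is
\[
(-1)^{l-1}\tau_{l-1}(m)/\tau_l(m)=(-1)^{l-1}/\la_l .
\]
\end{itemize}

\emph{Part (a).} The last entries of the two sides agree, so we discard them. For $l=m$ both sides are $e_1$. For $l<m$ the difference of the two sides is a combination of the first $l$ columns of $H'$. The coefficient of the $l$-th column cancels, and the last $l-1$ entries vanish. So the difference is zero.

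\emph{Part (b).} The columns of $H''$ are the barred columns $2,\dots,m$ of $H$. For $l<r$, the difference of the two sides is a combination of the first $l+1$ barred columns of $H$. The coefficient of column $l+1$ is
\[
-\frac{(-1)^{l-1}}{\ka_l}-\frac{\la_{l+1}}{\ka_l}\cdot\frac{(-1)^l}{\la_{l+1}}=0,
\]
and the last $l$ entries vanish. So the difference is zero.

For $l=r$, note that $H^{-1}$ is a product of $r$ bidiagonal matrices. Its first column is therefore supported on rows $1,\dots,r+1$. The first column of the identity $H^{-1}H=I$ then shows that the barred first column of $H$ lies in the span of the first $r$ columns of $H''$. So $\bar\zeta_r$ lies in this span. Its last $r$ entries are those of $\zeta''_r$, and hence $\bar\zeta_r=\zeta''_r$.

\emph{Part (c).} Consider $\la_l\zeta_l-\nu_lA\hat\zeta_l-\nu_l\zeta_{l-1}$. As $A\hat H=H$, it is a combination of the first $l$ columns of $H$, and the coefficient of the $l$-th column cancels. For $l\ge2$, the last $l-1$ entries of $A\hat\zeta_l$ are $(-1,0,\dots,0)$, those of $\zeta_{l-1}$ are $(1,0,\dots,0)$, and those of $\zeta_l$ vanish. So the vector is zero.

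\emph{Part (d).} Since $H=\hat HA$, column $j$ of $H$ is a multiple of column $j$ of $\hat H$ minus column $j+1$ of $\hat H$. The difference of the two sides is thus a combination of the first $l+1$ columns of $\hat H$. The coefficient of column $l+1$ is
\[
-\frac{(-1)^{l-1}}{\la_l}-\frac{\nu_{l+1}}{\la_l}\cdot\frac{(-1)^l}{\nu_{l+1}}=0,
\]
and the last $l$ entries vanish. So the difference is zero. \qed

\end{document}
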